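# Shortest Augmenting Paths for Linear Matroid Parity in Polylogarithmic Depth

Claude

*Autonomous unpublished manuscript*

## Abstract

Linear matroid parity contains both nonbipartite matching and linear matroid intersection. Gabow and Stallmann (1986) gave an augmenting path search for it, and Hamada and Iwata (2026) recently showed how to make the search return a shortest path. These searches look inherently sequential, because each blossom changes the matrix in which later blossoms are sought.

In this paper, we show that a shortest augmenting path can be found deterministically in $\mathsf{NC}^3$, even for arbitrary nonnegative costs written in binary. The algorithm forms no blossoms. It takes unions of known sets of lines and discards those that are linearly redundant, for a logarithmic number of rounds. Its correctness rests on a new structure theorem: a shortest augmenting path can be halved recursively so that every piece is optimal for a linear test of bounded degree.

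Consequently, one can decide in $\mathsf{NC}^3$ whether an independent parity set is maximum. One can also decide, with no solution supplied, whether an instance has exactly one parity base, and find it. We do not settle whether the full linear matroid parity problem is in $\mathsf{NC}$.

## 1 Introduction

### 1.1 Background

In the *linear matroid parity* problem, the columns of an $r\times n$ matrix are partitioned into pairs, called *lines*. The task is to find a largest set of lines whose columns are linearly independent. For matroids given by an oracle the problem needs exponentially many queries [JK82, Lov81], but Lovász [Lov81] solved the linear case in polynomial time. Gabow and Stallmann [GS86] gave an augmenting path algorithm. Hamada and Iwata [HI26] found shortest augmenting paths and thereby obtained a deterministic bound of $O(nr^2)$.

The parallel complexity is less well understood. Randomized algorithms of polylogarithmic depth have long been known [Lov79, NSV94]. Chatterjee, Ghosh, Gurjar, Raj, and Thierauf [CGGRT26] recently placed bipartite matching in $\mathsf{NC}$, but their criterion certifies Hall-type obstructions and does not capture odd components. For linear matroid parity, we know of no deterministic $\mathsf{NC}$ algorithm in the literature even for a single augmentation, or for testing whether a given solution is optimal.

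In the bipartite case a single augmentation is a reachability problem, solved by repeated squaring. Three obstacles prevent this for linear matroid parity.

1. Blossoms can be nested to linear depth. Each one causes a pivot that may create or destroy the entries forming the next.
2. A subpath of a shortest augmenting path need not be shortest. Moreover, joining two valid subpaths may give a singular matrix, even if they are disjoint.
3. The natural ends of the useful subpaths are auxiliary vectors created during the search. They are not known in advance, so they cannot index a table.

### 1.2 Techniques and Contributions

We overcome these obstacles as follows.

1. We use a blossom search only in the analysis. With generic weights, its events do not coincide, and it ends with a dual solution whose tight graph consists of a forest and nested odd cycles.
2. We attach an outerplanar graph to the shortest path. Every part of this graph with a small boundary gives the unique optimum of a related problem. Separators then yield a decomposition of logarithmic depth.
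3. We assign to each set of lines a vector of polynomially many Pfaffians. A minimum-weight basis of these vectors serves all possible auxiliary ends at once.

Throughout, the field $\mathbf K$ is $\mathbb Q$ or a fixed finite field, and $\mathsf{NC}^k$ refers to uniform Boolean circuits of polynomial size and depth $O(\log^k)$.

**Theorem 1.1.** *Given a linear matroid parity instance, an independent parity set $J$, and nonnegative integer costs on the lines written in binary, one can find a minimum-cost augmenting path for $J$, or report that $J$ is maximum, in $\mathsf{NC}^3$.*

Unit costs give the shortest augmenting paths of [HI26]. Repeating the theorem closes an additive gap of $g$ lines in depth $O((g+1)\log^3)$ with polynomial size. Hence the exact problem is in $\mathsf{NC}$ as soon as it can be solved there within a polylogarithmic additive error.

The next theorem needs no initial solution and no promise on the input.

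**Theorem 1.2.** *Given a linear matroid parity instance and an integer $K\ge1$ in unary, one can decide in $\mathsf{NC}^3$ whether the number of parity bases lies between $1$ and $K$, and list them all if it does. In particular, testing for a unique parity base is in $\mathsf{NC}^3$.*

For graphs, the case $K=1$ is the question of Lovász on unique perfect matchings; see [KVV85, HMT06, Ngu20]. Theorem 1.2 answers it in the generality of linear matroid parity.

### 1.3 Related Work

**Deterministic parallel algorithms.** Bipartite matching [FGT16], linear matroid intersection [GT17], and general matching [ST17] were shown to have polylogarithmic-depth circuits of quasi-polynomial size. The bipartite case is now in $\mathsf{NC}$ [CGGRT26]; see also [KS26]. Agrawal, Hoang, and Thierauf [AHT07] list the perfect matchings of a graph in $\mathsf{NC}^2$ under the promise that there are polynomially many. We use their hashing method and remove the promise.

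**Blossoms for linear matroids.** The search in our analysis is the primal-dual search of Edmonds [Edm65]. It uses dummy lines and retired vertices as in [HI26], which builds on [GS86, IK22]. Decompositions of shortest alternating paths in graphs also underlie [IKY25].

**Pruning by linear algebra.** Keeping a minimum-weight basis of partial solutions is the method of representative sets [BCKN15, FLPS16]; compare the identity test of Raz and Shpilka [RS05]. Halving a recursive structure is familiar from circuit depth reduction [VSBR83]. The new ingredient is that tests of constant degree suffice for augmenting paths (Theorem 3.2).

### 1.4 Organization

Section 2 fixes notation. Section 3 gives the algorithm and states the structure theorem. Section 4 constructs a dual certificate, and Section 5 derives the structure theorem from it. Section 6 proves Theorems 1.1 and 1.2, and Section 7 concludes.

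## 2 Preliminaries

### 2.1 Notation and Problem Formulation

Let $A$ be an $r\times n$ matrix of full row rank with column set $V$, and let $L=\{\ell_1,\dots,\ell_m\}$ be the set of lines. For a set $Z$ of lines, $V(Z)$ denotes their union. Such a union is a *parity set*. It is a *parity base* if it is also a base.

Given an independent parity set $J$, add a set $S_0$ of unit vectors, called *singletons*, so that $B=J\cup S_0$ is a base. Let $C$ be the matrix expressing the columns of $V\setminus J$ in this base, and put

$$\Gamma=\begin{pmatrix}O&C\\-C^\top&O\end{pmatrix}.\tag{1}$$

For $X\subseteq V\cup S_0$, the set $B\triangle X$ is a base if and only if the principal submatrix $\Gamma[X]$ is nonsingular. An *augmenting path* is such a set of the form $X=\{s,t\}\cup V(Z)$, where $s,t$ are distinct singletons and $Z\subseteq L$. Its cost is the total cost of $Z$. In this case $J\triangle V(Z)$ is an independent parity set with one more line.

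We use the theorem of Gabow and Stallmann [GS86] that $J$ is maximum if and only if there is no augmenting path; see also [HI26, Section 2].

Determinants, inverses, ranks, and Pfaffians can be computed in $\mathsf{NC}^2$ [Ber84, Mul87, MSV04]. The same holds for Pfaffians whose entries are univariate polynomials of polynomial degree [BCP83, MSV04].

### 2.2 Linear-Algebraic Framework

Let $\Delta$ be an alternating matrix, and let $X=(v_1,\dots,v_k)$ be a sequence of its indices. Write $\operatorname{Pf}_\Delta(X)$ for the Pfaffian of $(\Delta_{v_iv_j})_{i,j}$. This is $1$ for the empty sequence, and $0$ if $k$ is odd or an index repeats.

We regard each line as an ordered pair. Inside a Pfaffian, a set of lines stands for the concatenation of these pairs. The order of the pairs does not affect the sign.

From now on, $\Gamma$ is *any* alternating matrix indexed by $V\cup\{s,t\}$. Call $Z\subseteq L$ a *link* if $\operatorname{Pf}_\Gamma(s,t,Z)\ne0$. We prove the following.

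**Theorem 2.1.** *For nonnegative integer costs written in binary, one can find a minimum-cost link, or report that there is none, in $\mathsf{NC}^3$.*

For each $v\in V$, introduce an index $v^\circ$ with $\Gamma_{v^\circ v}=-\Gamma_{vv^\circ}=1$ and all other entries zero. The *signature* of $Z\subseteq L$ is the vector

$$\phi(Z)=\bigl(\operatorname{Pf}_\Gamma(U^\circ,Z)\bigr)_{U\subseteq V,\ |U|\le74},$$

where $U^\circ$ lists the indices $v^\circ$, $v\in U$, in a fixed order. Thus the signature records, with signs, the Pfaffians obtained by deleting at most $74$ elements from $V(Z)$. It has polynomially many coordinates.

**Lemma 2.2.** *Let $\Delta$ be an alternating matrix on a superset of $V$ that agrees with $\Gamma$ on $V$. For every sequence $S$ of at most $74$ indices of $\Delta$, there is a linear functional $f$ such that $\operatorname{Pf}_\Delta(S,Z)=f(\phi(Z))$ for all $Z\subseteq L$.*

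*Proof.* Expand the Pfaffian according to the set $I$ of positions of $S$ that are paired among themselves. The term for $I$ has a coefficient independent of $Z$, multiplied by the Pfaffian on $(S\setminus I,Z)$ in which the block on $S\setminus I$ is zero. In the latter Pfaffian, each $u\in S\setminus I$ may be replaced by the formal combination $\sum_{v\in V}\Delta_{uv}v^\circ$. Multilinearity gives the claim. ∎

**Lemma 2.3.** *Suppose $\Delta_{pq}=0$, and define $\Delta'_{uv}=\Delta_{uv}+\operatorname{Pf}_\Delta(u,v,p,q)$. Then, for every sequence $X$,*

$$\operatorname{Pf}_{\Delta'}(X)=\operatorname{Pf}_\Delta(X)+\operatorname{Pf}_\Delta(X,p,q).$$

*Proof.* In the matrix on $(X,p,q)$, replace the zero entry between the last two positions by $1$. Expanding the Pfaffian in this entry gives the right side. Taking the Schur complement of the last two positions gives the left side. ∎

We refer to the passage from $\Delta$ to $\Delta'$ as *summing out* the pair $(p,q)$.

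## 3 The Parallel Algorithm

### 3.1 Extreme Sets

Let $c_j$ be the cost of $\ell_j$, and define the *weight* $w(\ell_j)=3^mc_j+3^{j-1}$. Identify sets of lines with their incidence vectors, and extend $w$ linearly. Reading the weight modulo $3^m$ in base three shows that

$$\text{distinct vectors in }\{0,1,2\}^L\text{ have distinct weights.}\tag{2}$$

In particular, if a link exists, the lightest link is unique. It also has minimum cost.

**Definition 3.1.** A set $Z\subseteq L$ is *extreme* if $\phi(Z)$ is not in the span of $\{\phi(Z'):Z'\subseteq L,\ w(Z')<w(Z)\}$.

Equivalently, some linear functional of the signature is nonzero at $Z$ and zero at all lighter sets. The empty set is extreme.

**Theorem 3.2 (Structure theorem).** *Suppose that a link exists. There is a family $\mathcal Z$ of extreme sets, containing the lightest link, with the following property. Every nonempty $Z\in\mathcal Z$ is the union of at most $19$ members of $\mathcal Z$, each of size at most $|Z|/2$, and at most $12$ further lines.*

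### 3.2 Algorithm Description

For a family $\mathcal C$ of sets of lines, let $\mathsf{Prune}(\mathcal C)$ consist of those $Z\in\mathcal C$ whose signature is not spanned by the signatures of the lighter members of $\mathcal C$.

> **Algorithm 1.**
> 1. Set $\mathcal A_0=\{\emptyset\}$.
> 2. For $i=1,\dots,\lfloor\log_2m\rfloor+1$, let $\mathcal C_i$ consist of all unions of at most $19$ members of $\mathcal A_{i-1}$ and at most $12$ further lines. Set $\mathcal A_i=\mathsf{Prune}(\mathcal C_i)$.
> 3. Return the lightest link in the last family. If it contains no link, report that none exists.

*Proof of Theorem 2.1, assuming Theorem 3.2.* An extreme member of $\mathcal C$ always survives $\mathsf{Prune}(\mathcal C)$. By induction, $\mathcal A_i$ therefore contains every $Z\in\mathcal Z$ with $|Z|<2^i$. So the last family contains the lightest link whenever a link exists.

The signatures in $\mathcal A_i$ are linearly independent. Hence $|\mathcal A_i|\le(2m+1)^{74}$, and each $\mathcal C_i$ has polynomial size. A round consists of adding and comparing weights, computing Pfaffians, and computing two ranks for each candidate. This takes $\mathsf{NC}^2$.

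All signatures are computed from the input matrix, so bit lengths do not grow from round to round. There are $O(\log m)$ rounds. ∎

## 4 A Dual Certificate

### 4.1 Technical Outline

A nonzero Pfaffian has a perfect matching in its support graph. Dual solutions for weighted matching therefore give lower bounds on the weight of a link. These bounds may be weak because of cancellation. We remove the cancellation by inserting dummy lines during a primal-dual search.

The search is only a proof device, and its running time is irrelevant. We assume that a link exists. We also assume $\Gamma_{st}=0$, since otherwise Theorem 3.2 holds with $\mathcal Z=\{\emptyset\}$.

### 4.2 Notation and Invariants

The search maintains a time $\theta$ and an alternating matrix $\Gamma^*$. Its indices, called *vertices*, are $V\cup\{s,t\}$ and the ends of a set $\mathcal D$ of *dummy lines* of weight zero. An *edge* is a pair of vertices with a nonzero entry in $\Gamma^*$. Edges and lines are different objects, even when they have the same ends.

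**Blossoms.** The blossoms form a laminar family. Each blossom $B$ is a union of lines and one further vertex $q_B$, its *base*. The line $\{p_B,q_B\}$ containing the base is a dummy line, called the *stem*. Nested blossoms may share a stem.

**Dual variables.** Each vertex $v$ has a number $\sigma(v)$, and each blossom $B$ has a number $z_B\ge0$. Put

$$\operatorname{sl}(uv)=\sigma(u)+\sigma(v)+2\sum_{B\ni u,v}z_B.$$

An edge is *tight* if its slack $\operatorname{sl}$ is zero.

**Search tree.** The *nodes* of the search tree are disjoint vertex sets of three kinds:

- the root $\{s\}$;
- an original line;
- a set $B\cup\{p_B\}$, one for each maximal blossom $B$.

A nonroot node $N$ has one *inner* vertex $\iota(N)$, which is $p_B$ in the third case. All other vertices of nodes are *outer*. The *tree edge* of $N$ joins $\iota(N)$ to an outer vertex $\rho(N)$ of the parent node. Lines in no node are original and are called *free*.

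Some vertices of blossoms are *retired*. The remaining outer vertices are *active*. Each active vertex $v$ has a *label* $\chi(v)\subseteq L$, and $\chi(s)=\emptyset$.

The following invariants hold between events.

- **(I1)** Every edge has nonnegative slack, and every line $\ell$ satisfies $\operatorname{sl}(\ell)=w(\ell)$. We have $\sigma(t)=0$, and $\sigma=w(\ell)/2$ on each free line $\ell$.
- **(I2)** The tight edges not contained in a blossom are exactly the tree edges. The tight edges and lines inside a blossom form an odd cycle when its maximal proper sub-blossoms are contracted.
- **(I3)** A retired vertex has no neighbor outside its maximal blossom. In particular, every $\rho(N)$ is active.
- **(I4)** Every active vertex $v$ satisfies $\sigma(v)=w(\chi(v))-\theta$. If $v$ lies in a nonroot node $N$, then $\chi(v)=\chi(\rho(N))\sqcup\xi(v)$, where $\xi(v)$ is a nonempty set of original lines in $N$. Distinct active vertices of $N$ have distinct sets $\xi$.

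Initially $\Gamma^*=\Gamma$ and $\theta=\sigma(s)=0$. The root is the only node, and all lines are free.

**Lemma 4.1.** *Under (I4), the following hold.*

1. *Distinct active vertices have distinct labels.*
2. *Let $x,x'$ be active vertices in different nodes, and let $y,y'$ be active vertices in different nodes. If $\chi(x)+\chi(x')=\chi(y)+\chi(y')$, then $\{x,x'\}=\{y,y'\}$.*

*Proof.* The nodes containing a line of $\chi(v)$ are exactly the nonroot nodes on the tree path to $v$. So $\chi(v)$ determines the node of $v$, and then determines $v$ by (I4). This proves the first statement.

For the second, the common sum determines the union of the two root paths. Take a leaf $N$ of this union. Exactly one vertex of each pair lies in $N$, say $x$ and $y$, and the root paths of $x'$ and $y'$ avoid $N$. Restricting the sum to $N$ gives $\xi(x)=\xi(y)$, so $x=y$. The first statement then gives $x'=y'$. ∎

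### 4.3 Search Procedure

Increase $\theta$ at unit rate. At the same rate, decrease $\sigma$ on outer vertices, increase $\sigma$ on inner vertices, and increase $z_B$ for maximal blossoms. Slacks of lines, of tree edges, and of edges inside blossoms stay constant.

The slack of an edge decreases only in the three cases below, where $x$ and $x'$ are active.

| Edge | Becomes tight when $2\theta$ is the weight of |
|---|---|
| $xt$ | $2\chi(x)$ |
| $xa$, with $a$ on a free line $\ell$ | $2\chi(x)+\{\ell\}$ |
| $xx'$, with $x,x'$ in different nodes | $\chi(x)+\chi(x')$ |

An *event* occurs when such an edge becomes tight. By (2), edges that become tight together have the same vector in the right column. Only vectors of the second type contain a free line. By Lemma 4.1(1), a vector of the third type has an odd coordinate, so it is not of the first type.

Lemma 4.1 now shows that exactly one edge becomes tight, with one exception: both edges from one vertex $x$ to the two ends of a free line may do so. The events are processed as follows.

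**Stop.** If $xt$ becomes tight, the search ends.

**Grow.** Suppose $xa$ becomes tight, where $\ell=\{a,\bar a\}$ is free. Make $\ell$ a node with inner vertex $a$ and tree edge $xa$. Give $\bar a$ the label $\chi(x)\cup\{\ell\}$. If $x\bar a$ is also an edge, apply Shrink to it at once.

**Shrink.** Suppose $xx'$ becomes tight. Let $N_0$ be the lowest common ancestor of their nodes, with $x\notin N_0$. The two tree paths from $N_0$ to these nodes, excluding $N_0$, are the *branches*. The branch of $x'$ may be empty.

Let $Q$ be the union of the nodes on the branches. For the first node $N_1$ on the branch of $x$, put $u=\rho(N_1)$ and $a=\iota(N_1)$. Define $u'$ in the same way from the other branch, with $u'=x'$ if that branch is empty.

For every node $N$ on the branches, make $\iota(N)$ outer and give it the label

$$\chi(x)+\chi(x')-\chi(\rho(N)).\tag{3}$$

Then form a blossom $B$ with $z_B=0$ according to the following cases.

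**(a) $u\ne u'$.** Then $N_0$ has two outer vertices, so $N_0=B_0\cup\{p_{B_0}\}$ for a blossom $B_0$. Put $B=B_0\cup Q$. The new node keeps the stem and the tree edge of $N_0$.

**(b) $u=u'$.** Insert a dummy line $(p,q)$. For all old vertices $y\notin Q$ and $v\in Q$, set

$$\Gamma^*_{yp}\gets\Gamma^*_{ya},\qquad
\Gamma^*_{vq}\gets-\frac{\Gamma^*_{uv}}{\Gamma^*_{ua}},\qquad
\Gamma^*_{yv}\gets\Gamma^*_{yv}-\frac{\Gamma^*_{ya}\Gamma^*_{uv}}{\Gamma^*_{ua}}.\tag{4}$$

The right sides use the old values, and the matrix is kept alternating. All other entries at $p$ and $q$ are zero. Put $\sigma(p)=\sigma(a)$ and $\sigma(q)=\sigma(u)$. Let $B=Q\cup\{q\}$, with stem $(p,q)$ and tree edge $up$. Retire $a$ and $q$.

### 4.4 Basic Properties

**Lemma 4.2.** *Grow and Shrink restore (I1)–(I4).*

*Proof.* This is immediate for Grow, except for the possible tight edge $x\bar a$, which is passed to Shrink. We consider Shrink.

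*Invariants (I1) and (I2).* In case (a), no entry or slack changes. The tree paths and the edge $xx'$ form the required odd cycle.

In case (b), the tightness of $ua$ gives $\sigma(p)+\sigma(q)=0$. A new edge $yp$ has the old slack of $ya$, and a new edge $qv$ has the old slack of $uv$. An entry $\Gamma^*_{yv}$ changes only if $ya$ and $uv$ were edges. No old blossom meets both $Q$ and its complement, so in that case

$$\operatorname{sl}(yv)=\operatorname{sl}(ya)+\operatorname{sl}(uv)\ge0.$$

This proves (I1).

The only tight edge at the inner vertex $a$ was $ua$. So the displayed slack is positive unless $y=u$, and (4) deletes all edges from $u$ to $Q$. The only change to the tight edges is therefore that the two cycle edges at $u$ move to $q$, and that $up$ is added. This proves (I2).

*Invariant (I3).* After (4), neither $a$ nor $q$ has a neighbor outside $B$. A previously retired vertex in $Q$ is not adjacent to $u$, and one outside $Q$ is not adjacent to $a$. Thus (4) changes no entry at such a vertex.

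*Invariant (I4).* The tightness of the tree edge gives $\sigma(\iota(N))=\theta-w(\chi(\rho(N)))$. Since $2\theta=w(\chi(x)+\chi(x'))$, this equals the weight of (3) minus $\theta$, as required.

If $N$ lies on the branch of $x$, then (3) is the disjoint union of $\chi(x')$ and the nonempty part of $\chi(x)$ in $N$ and its descendants. The other branch is symmetric. Hence all old and new labels in the new node have the form required by (I4). It remains to show that they are distinct. We apply Lemma 4.1 to the state before the operation.

Suppose that two new labels coincide. Then the two nodes have the same vertex $\rho$. They must be the first nodes of the two branches, so $u=u'$. One of their inner vertices is $a$, which is retired.

Suppose that the new label of $\iota(N)$ equals an old label $\chi(v)$. Then

$$\chi(v)+\chi(\rho(N))=\chi(x)+\chi(x').$$

The right side contains a line of $N$. So $v$ is not in the node of $\rho(N)$, and Lemma 4.1(2) gives $\rho(N)\in\{x,x'\}$. This is possible only if $\rho(N)=x'\in N_0$ and $N=N_1$. Again $u=u'$, and $\iota(N)=a$ is retired. ∎

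**Lemma 4.3.** *At every stage there is an alternating matrix $\widetilde\Gamma$ on all vertices that agrees with $\Gamma$ on $V\cup\{s,t\}$ and satisfies, for every sequence $X$,*

$$\sum_{D\subseteq\mathcal D}\operatorname{Pf}_{\Gamma^*}(X,D)=\operatorname{Pf}_{\widetilde\Gamma}(X).$$

*Proof.* Just after (4), we have $\Gamma^*_{pq}=0$. Summing out $(p,q)$ adds $-\Gamma^*_{yp}\Gamma^*_{vq}$ to the entry $yv$ for $y\notin Q$ and $v\in Q$. It changes no other entry between old vertices. It therefore restores the previous matrix on the old vertices.

Apply Lemma 2.3 to the dummy lines in the reverse order of their insertion. ∎

### 4.5 Lower Bound

A *boundary condition* is a pair $(S,\mathcal F)$, where $S$ is a set of vertices and $\mathcal F\subseteq\mathcal D$. A *solution* for it is a pair $(Y,M)$ such that:

- $Y$ is a set of original or dummy lines, none of which belongs to $\mathcal F$ or meets $S$;
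- $M$ is a perfect matching of $S\cup V(Y)$ consisting of edges.

A stem is *blocked* if it belongs to $\mathcal F$ or meets $S$. For each blossom $B$, define

$$\beta_B=\begin{cases}0&\text{if }|S\cap B|\text{ is even},\\
1&\text{if }|S\cap B|\text{ is odd and the stem of }B\text{ is blocked},\\
-1&\text{otherwise}.\end{cases}$$

For a solution, let $\kappa_B$ be the number of edges of $M$ with exactly one end in $B$. Let $\epsilon_B$ be $1$ if the stem of $B$ is in $Y$, and $0$ otherwise. Call the solution *tight* if all edges of $M$ are tight and $\kappa_B-\epsilon_B=\beta_B$ for every $B$.

**Lemma 4.4.** *Every solution satisfies*

$$w(Y)\ge-\sigma(S)+\sum_Bz_B\bigl(\beta_B-|S\cap B|\bigr).$$

*If all $z_B$ are positive, equality holds exactly for the tight solutions.*

*Proof.* Let $y_B$ and $m_B$ count the lines of $Y$ and the edges of $M$ inside $B$. Counting the covered vertices of $B$ gives

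$$|S\cap B|+2y_B+\epsilon_B=2m_B+\kappa_B.\tag{5}$$

By (I1) and the definition of slack,

$$w(Y)=\sigma(V(Y))+2\sum_Bz_By_B,\qquad
\operatorname{sl}(M)=\sigma(S)+\sigma(V(Y))+2\sum_Bz_Bm_B.$$

Subtracting and using (5), we obtain

$$w(Y)=\operatorname{sl}(M)-\sigma(S)+\sum_Bz_B\bigl(\kappa_B-\epsilon_B-|S\cap B|\bigr).$$

By (5), $\kappa_B-\epsilon_B$ has the parity of $|S\cap B|$. It is at least $-1$, and it is nonnegative if the stem is blocked. Hence it is at least $\beta_B$. Finally, $\operatorname{sl}(M)\ge0$. ∎

**Lemma 4.5.** *The search reaches Stop, and at that time every $z_B$ is positive.*

*Proof.* Let $Z$ be a link. By Lemma 4.3, some $\operatorname{Pf}_{\Gamma^*}(s,t,Z,D)$ is nonzero. This gives a solution of weight $w(Z)$ for $(\{s,t\},\emptyset)$. Lemma 4.4 shows that $w(Z)\ge-\sigma(s)-\sigma(t)=\theta$ throughout the search.

After an event has been processed, (I2) shows that no edge of decreasing slack is tight. Events therefore occur at strictly increasing times, and these times are multiples of $1/2$. Since $\theta$ is bounded, the search reaches Stop. Each blossom is maximal for a positive amount of time after its creation, so its dual variable is positive. ∎

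## 5 Proof of the Structure Theorem

We now fix the final state of the search. Let $G_0$ be the multigraph of all tight edges, including the last edge $xt$, and all lines. By (I2), contracting the maximal blossoms turns $G_0$ into a forest.

### 5.1 Tight Solutions Are Extreme

**Lemma 5.1.** *A boundary condition has at most one tight solution.*

*Proof.* For a tight solution $(Y,M)$, let $\widehat M$ consist of $M$ and all lines that are outside $Y$ and disjoint from $S$. This is a matching in $G_0$. It determines $(Y,M)$, and the set of vertices that it covers depends only on $S$.

Apart from a blocked stem, at most one member of $\widehat M$ leaves any blossom $B$. Indeed, if the stem is blocked, the number is $\kappa_B=\beta_B\le1$. Otherwise it is $\kappa_B+1-\epsilon_B=\beta_B+1\le1$.

Suppose there are two tight solutions. The symmetric difference of their matchings contains an alternating cycle. This cycle uses no blocked stem, since such a stem belongs to both matchings or to neither. So it crosses the boundary of each blossom either not at all, or exactly once with each matching.

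Take the smallest blossom containing the cycle, or the whole graph if there is none. Contract the maximal blossoms properly inside it. The cycle becomes a cycle that still alternates between the two matchings, and hence is even. But the contracted graph is an odd cycle or a forest, a contradiction. ∎

**Lemma 5.2.** *Let $(Y,M)$ be a tight solution for $(S,\mathcal F)$, and define*

$$\Phi(Z)=\sum_{D\subseteq\mathcal D\setminus\mathcal F}\operatorname{Pf}_{\Gamma^*}(S,Z,D)\qquad(Z\subseteq L).$$

*Then $\Phi(Y\cap L)\ne0$, and $\Phi(Z)=0$ for all $Z$ lighter than $Y\cap L$. If $|S|+2|\mathcal F|\le74$, then $Y\cap L$ is extreme.*

*Proof.* The nonzero terms in the expansion of $\Phi(Z)$ correspond to the solutions whose set of original lines is $Z$. Each such solution has weight $w(Z)$.

By Lemma 4.4, there are no such terms if $w(Z)<w(Y)$. For $Z=Y\cap L$, every such solution is tight, so there is exactly one term by Lemma 5.1. This proves the first statement.

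By inclusion–exclusion and Lemma 4.3,

$$\Phi(Z)=\sum_{E\subseteq\mathcal F}(-1)^{|E|}\operatorname{Pf}_{\widetilde\Gamma}(S,E,Z).$$

If $|S|+2|\mathcal F|\le74$, Lemma 2.2 shows that $\Phi(Z)$ is a linear functional of $\phi(Z)$. Hence $Y\cap L$ is extreme. ∎

### 5.2 The Outerplanar Graph of the Path

**Lemma 5.3.** *There is an $s$–$t$ path $P$ in $G_0$ that alternates between edges and lines. If $P$ meets a blossom $B$, it meets $B$ in a single subpath with $q_B$ at one end.*

*Proof.* We first show by induction that, for every blossom $B$ and every $v\in B$, there is an even alternating path inside $B$ from $q_B$ to $v$. This path is trivial or starts with an edge, and it meets sub-blossoms as the lemma requires.

On the odd cycle of $B$, the lines form a perfect matching of the contracted vertices other than the one containing $q_B$. Start at that contracted vertex. If it contains $v$, use the induction hypothesis. Otherwise, go around the cycle in the direction that reaches the contracted vertex containing $v$ through its line. Expand each sub-blossom on the way by the induction hypothesis.

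To obtain $P$, follow the search tree from $s$ to $x$, expand its blossoms in this way, and append $xt$. ∎

Let $e_0,\dots,e_k$ be the edges of $P$ in order, so that consecutive edges are separated by a line. If $P$ meets a blossom $B$, then it contains the stem of $B$ and exactly one edge $e_B$ leaving $B$. Let $f_B$ be the edge of $P$ at $q_B$.

Define a graph $H$ with vertex set $\{e_0,\dots,e_k\}$. It consists of the path $e_0e_1\cdots e_k$ and a chord $e_Bf_B$ for every blossom $B$ met by $P$, omitting loops.

The edges of $P$ that meet $B$ form the interval between $f_B$ and $e_B$. Nested blossoms give nested intervals. Disjoint blossoms give intervals that share at most an end. So the chords do not cross, and $H$ is outerplanar.

For $R\subseteq V(H)$, let $\partial R$ be the set of neighbors of $R$ in $H$ that lie outside $R$. Let $Z(R)$ be the set of original lines of $P$ whose two adjacent edges both belong to $R$.

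**Lemma 5.4.** *If $|\partial R|\le12$, then $Z(R)$ is extreme. Moreover, $Z(V(H))$ is the lightest link.*

*Proof.* Let $Y$ consist of all lines of $P$, original or dummy, whose two adjacent edges belong to $R$. Let $S$ consist of the ends of edges in $R$ that are not in $V(Y)$. Let $\mathcal F$ consist of the dummy lines meeting an edge of $\partial R$. Then $(Y,R)$ is a solution for $(S,\mathcal F)$.

Each vertex of $S$ is $s$, or $t$, or the mate of an end of an edge in $\partial R$. Hence

$$|S|+2|\mathcal F|\le(2|\partial R|+2)+4|\partial R|\le74.$$

All edges in $R$ are tight. For each blossom $B$, we have $\kappa_B\le1$, and $\kappa_B=1$ only if $P$ meets $B$ and $e_B\in R$. We check that $\kappa_B-\epsilon_B=\beta_B$, using the parity relation (5).

- If $\kappa_B=\epsilon_B$, then $|S\cap B|$ is even, and $\beta_B=0$.
- If $\kappa_B=0$ and $\epsilon_B=1$, then $|S\cap B|$ is odd. The stem lies in $Y$, so it is not blocked, and $\beta_B=-1$.
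- If $\kappa_B=1$ and $\epsilon_B=0$, then $|S\cap B|$ is odd. The chord gives $f_B\in R\cup\partial R$. If $f_B\in R$, then $q_B\in S$. If $f_B\in\partial R$, then the stem lies in $\mathcal F$. In both cases the stem is blocked, and $\beta_B=1$.

Thus the solution is tight, and Lemma 5.2 shows that $Z(R)=Y\cap L$ is extreme.

For $R=V(H)$, we have $S=\{s,t\}$ and $\mathcal F=\emptyset$. Then $\Phi(Z)=\operatorname{Pf}_\Gamma(s,t,Z)$ by Lemma 4.3. Lemma 5.2 shows that $Z(V(H))$ is the lightest link. ∎

### 5.3 Path Decomposition

An outerplanar graph has treewidth at most two. Hence, for any nonnegative weights on its vertices, one can delete at most three vertices so that every remaining component has at most half of the total weight [RS86].

*Proof of Theorem 3.2.* Put

$$\mathcal Z=\{Z(R):R\subseteq V(H),\ |\partial R|\le12\}.$$

By Lemma 5.4, its members are extreme and include the lightest link.

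Fix $R$ with $|\partial R|\le12$. Apply the separator property to $H$ with two weight functions:

- weight one on each $e_i$ that is immediately followed on $P$ by a line of $Z(R)$;
- weight one on each member of $\partial R$.

All other weights are zero. Let $E$ be the union of the two separators, so $|E|\le6$. Let $R_1,\dots,R_h$ be the components of $H[R\setminus E]$.

Each $R_j$ lies in one component of $H-E$. The first separator gives $|Z(R_j)|\le|Z(R)|/2$. A neighbor of $R_j$ outside $R_j$ lies either in $E$, or in $\partial R$ and in the same component of $H-E$. The second separator therefore gives $|\partial R_j|\le6+6=12$. So $Z(R_j)\in\mathcal Z$.

The set $R$ is a union of at most $|\partial R|+1\le13$ intervals of the path $e_0\cdots e_k$. Deleting $E$ leaves at most $19$ intervals, so $h\le19$.

Finally, each $Z(R_j)$ is contained in $Z(R)$. A line of $Z(R)$ that is not adjacent to an edge of $E$ has both adjacent edges in the same $R_j$, and thus belongs to $Z(R_j)$. At most $2|E|\le12$ lines remain. ∎

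## 6 Overall Complexity and Applications

*Proof of Theorem 1.1.* Choose the singletons greedily among the unit vectors. This is done in parallel by computing the ranks of all prefixes. Then compute the matrix $\Gamma$ in (1). Both steps are in $\mathsf{NC}^2$.

For each pair $s,t$ of singletons, the augmenting paths with these singletons correspond to the links of $\Gamma[V\cup\{s,t\}]$. Apply Theorem 2.1 to all pairs in parallel, and return the cheapest result. If no pair has a link, then $J$ is maximum. ∎

*Proof of Theorem 1.2.* We may assume that $r$ is even. The proof has two steps: finding candidates by the method of [AHT07], and testing whether the list is complete.

*Finding candidates.* Let $a_j,\bar a_j$ be the columns of $\ell_j$. The expansion underlying [Lov79] is

$$\operatorname{Pf}\Bigl(\sum_jx_j(a_j\bar a_j^\top-\bar a_ja_j^\top)\Bigr)
=\sum_{B\text{ a parity base}}\pm\det A[B]\prod_{\ell_j\subseteq B}x_j.$$

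For each of the first $(m+1)K^2$ primes $p$, substitute $x_j=\tau^{\,2^j\bmod p}$. Compute the resulting polynomial in $\tau$, and also the polynomials obtained by setting one $x_j$ to zero.

For each nonzero coefficient, form the set of lines whose deletion makes that coefficient vanish. Let $\mathcal P$ be the collection of all sets so obtained that are parity bases.

Suppose there are at most $K$ parity bases. The integers $\sum_{\ell_j\subseteq B}2^j$ are distinct and smaller than $2^{m+1}$. The product of their pairwise differences has fewer than $(m+1)K^2$ prime factors. So some chosen prime gives distinct exponents to all parity bases, and $\mathcal P$ contains them all. Consequently, we may answer negatively if $\mathcal P$ is empty or has more than $K$ members.

*Testing completeness.* Call a pair $(B,j)$ *open* if $B\in\mathcal P$ and no member of $\mathcal P$ agrees with $B$ on $\ell_1,\dots,\ell_{j-1}$ while differing on $\ell_j$.

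An unlisted parity base exists if and only if, for some open pair $(B,j)$, there is a parity base with this pattern. Such a base is unlisted by definition. Conversely, given an unlisted parity base, choose $B\in\mathcal P$ that agrees with it on the longest initial segment of lines.

For each open pair, form (1) with respect to the base $B$. Delete $\ell_1,\dots,\ell_{j-1}$, and use the two ends of $\ell_j$ as $s$ and $t$. A parity base with the required pattern exists exactly when this instance has a link. Apply Theorem 2.1 to all open pairs in parallel.

If a link is found, then $\mathcal P$ is incomplete, so there are more than $K$ parity bases. Otherwise, $\mathcal P$ is the complete list. ∎

## 7 Conclusion

We have shown that the augmenting path search for linear matroid parity is parallelizable, despite its nested blossoms and pivots. The reason is that a shortest path decomposes, to logarithmic depth, into pieces that are optimal for linear tests of constant degree. Theorems 2.1 and 3.2 hold for arbitrary alternating matrices, and do not use the block form (1).

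The result does not place the full problem in $\mathsf{NC}$. That would require polynomially many augmentations at once. When many paths compete for the same lines, their pieces are optimal only with respect to unknown prices, and our fixed weights no longer identify them.

Two smaller questions also remain. The polynomial size of our circuits has a very large exponent, which we have not tried to reduce. It would also be useful to allow negative costs that create no improving exchange, since this would give a parallel optimality test for weighted linear matroid parity.

## References

- [AHT07] M. Agrawal, T. M. Hoang, T. Thierauf. The polynomially bounded perfect matching problem is in NC². STACS 2007.
- [BCKN15] H. L. Bodlaender, M. Cygan, S. Kratsch, J. Nederlof. Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth. *Inf. Comput.* 243, 2015.
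- [BCP83] A. Borodin, S. Cook, N. Pippenger. Parallel computation for well-endowed rings and space-bounded probabilistic machines. *Inf. Control* 58, 1983.
- [Ber84] S. J. Berkowitz. On computing the determinant in small parallel time using a small number of processors. *Inf. Process. Lett.* 18, 1984.
- [CGGRT26] A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, T. Thierauf. Bipartite matching is in NC. Preprint, 2026.
- [Edm65] J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. *J. Res. Nat. Bur. Standards* 69B, 1965.
- [FGT16] S. Fenner, R. Gurjar, T. Thierauf. Bipartite perfect matching is in quasi-NC. STOC 2016.
- [FLPS16] F. V. Fomin, D. Lokshtanov, F. Panolan, S. Saurabh. Efficient computation of representative families with applications in parameterized and exact algorithms. *J. ACM* 63, 2016.
- [GS86] H. N. Gabow, M. Stallmann. An augmenting path algorithm for linear matroid parity. *Combinatorica* 6, 1986.
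- [GT17] R. Gurjar, T. Thierauf. Linear matroid intersection is in quasi-NC. STOC 2017.
- [HI26] K. Hamada, S. Iwata. A shortest augmenting path algorithm for linear matroid parity. arXiv:2610.03030, 2026.
- [HMT06] T. M. Hoang, M. Mahajan, T. Thierauf. On the bipartite unique perfect matching problem. ICALP 2006.
- [IK22] S. Iwata, Y. Kobayashi. A weighted linear matroid parity algorithm. *SIAM J. Comput.* 51, 2022.
- [IKY25] T. Izumi, N. Kitamura, Y. Yamaguchi. Forgetting alternation and blossoms. Preprint, 2025.
- [JK82] P. M. Jensen, B. Korte. Complexity of matroid property algorithms. *SIAM J. Comput.* 11, 1982.
- [KS26] S. Kopparty, S. Saraf. On the CGGRT criterion for detecting bipartite perfect matchings in NC. arXiv:2607.15554, 2026.
- [KVV85] D. Kozen, U. V. Vazirani, V. V. Vazirani. NC algorithms for comparability graphs, interval graphs, and testing for unique perfect matching. FSTTCS 1985.
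- [Lov79] L. Lovász. On determinants, matchings, and random algorithms. FCT 1979.
- [Lov81] L. Lovász. The matroid matching problem. In *Algebraic Methods in Graph Theory*, 1981.
- [MSV04] M. Mahajan, P. R. Subramanya, V. Vinay. The combinatorial approach yields an NC algorithm for computing Pfaffians. *Discrete Appl. Math.* 143, 2004.
- [Mul87] K. Mulmuley. A fast parallel algorithm to compute the rank of a matrix over an arbitrary field. *Combinatorica* 7, 1987.
- [Ngu20] L. T. D. Nguyễn. Unique perfect matchings, forbidden transitions and proof nets for linear logic with Mix. *Log. Methods Comput. Sci.* 16, 2020.
- [NSV94] H. Narayanan, H. Saran, V. V. Vazirani. Randomized parallel algorithms for matroid union and intersection, with applications to arborescences and edge-disjoint spanning trees. *SIAM J. Comput.* 23, 1994.
- [RS05] R. Raz, A. Shpilka. Deterministic polynomial identity testing in non-commutative models. *Comput. Complexity* 14, 2005.
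- [RS86] N. Robertson, P. D. Seymour. Graph minors II: Algorithmic aspects of tree-width. *J. Algorithms* 7, 1986.
- [ST17] O. Svensson, J. Tarnawski. The matching problem in general graphs is in quasi-NC. FOCS 2017.
- [VSBR83] L. G. Valiant, S. Skyum, S. Berkowitz, C. Rackoff. Fast parallel computation of polynomials using few processors. *SIAM J. Comput.* 12, 1983.
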